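\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathrm{e}}

\title{More than half of the maximin share for many submodular agents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study maximin share (MMS) allocations of indivisible goods among $n$ agents with submodular valuations and equal entitlements. Ben Uziahu and Feige showed that every agent can be given $\frac{10}{27}$ of her MMS. We prove that there is a constant $c>0$ such that $(\frac12+c)$-MMS allocations exist for all sufficiently large $n$. For XOS valuations no ratio above $\frac12$ is possible for any $n\ge2$, so our result separates the two classes. If shares are computed at entitlement $\frac{1-\eps}{n}$ rather than $\frac1n$, we obtain the ratio $1-\frac1\ee-\eps$.
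\end{abstract}

\section{Introduction}

A set $\M$ of indivisible items is to be divided among $n$ equally entitled agents. Agent $i$ has a monotone valuation $v_i$ with $v_i(\emptyset)=0$. We ask what fraction of her share every agent can be guaranteed when valuations are submodular. The ratio $\frac12$ is a natural barrier here, because it cannot be exceeded by any argument that also works for XOS valuations. We show that submodular agents can get more, provided that there are many of them.

\subsection{Fairness notions and classes of valuations}

Write $S+e=S\cup\{e\}$ and $v(S\mid C)=v(S\cup C)-v(C)$. A monotone function $v$ is \emph{submodular} if $v(e\mid C)$ is nonincreasing in $C$. It is \emph{XOS} if it is a maximum of additive functions. Submodular valuations are XOS.

\begin{definition}
The \emph{maximin share} $MMS_i$ \cite{Bud} is the largest $z$ such that $\M$ can be partitioned into $n$ bundles, each of $v_i$-value at least $z$. The \emph{anyprice share} $APS_i(b)$ \cite{BEF} is the largest $z$ for which some random set always has $v_i$-value at least $z$ and contains each item with probability at most $b$. An allocation is \emph{$\rho$-MMS} if every agent $i$ gets value at least $\rho\cdot MMS_i$.
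\end{definition}

\subsection{Our main results}

\begin{theorem}\label{main}
There are constants $c>0$ and $n_0$ such that every instance with $n\ge n_0$ submodular agents has a $(\frac12+c)$-MMS allocation.
\end{theorem}

Nothing is assumed about the number of items or their values. A small relaxation of the benchmark gives a much larger ratio.

\begin{theorem}\label{relaxed}
For every $\eps\in(0,1)$ and all sufficiently large $n$, every instance with $n$ submodular agents has an allocation that gives each agent $i$ value at least $(1-\frac1\ee-\eps)\cdot APS_i(\frac{1-\eps}n)$. In particular, this ratio holds for the maximin share with respect to $\lceil n/(1-\eps)\rceil$ bundles.
\end{theorem}

The following example shows the difficulty in passing from Theorem~\ref{relaxed} to Theorem~\ref{main}. There are $2n$ items. Each agent splits them into two groups of size $n$, and values a set at $\frac12$ for each group that it meets. To exceed $\frac12$ every agent needs two items, so not one item may be wasted. We show that every instance without very valuable items either has room to spare, or revolves around a common set of about $n$ or about $2n$ items. The first case is handled by approximate rounding, and the other two by exact matching arguments.

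Our proofs are existential. The constant $c$ is very small and $n_0$ is very large, and we do not compute them. We do not improve the known guarantees for small $n$ or for unequal entitlements. We leave open whether $\frac12$ can be guaranteed for every $n$, and whether $1-\frac1\ee-o(1)$ can be guaranteed without relaxing the benchmark.

\subsection{Related work}

\begin{itemize}
\item \emph{Submodular valuations.} Ghodsi et al.\ \cite{GHSSY} obtained $\frac13$-MMS. Ben Uziahu and Feige \cite{BF} obtained $\frac{10}{27}+\Omega(\frac1n)$, the best published ratio that we know of, and also $\frac13$-APS for arbitrary entitlements. Chekuri, Kulkarni, Mehta and Vondr\'ak \cite{CKMV} obtained $1-\frac1\ee-\eps$ when no item is worth more than $\eps$ times the MMS. No ratio above $\frac23$ is possible for any $n\ge2$ \cite{CCMS}.
\item \emph{XOS valuations.} The ratio $\frac5{16}$ is achievable \cite{LS}, and no ratio above $\frac12$ is, for any $n\ge2$ \cite{GHSSY}.
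\item \emph{Many additive agents.} Ezra and Garbuz \cite{EG} guarantee the exact APS under a relaxation like that of Theorem~\ref{relaxed}. Feige and Grinberg \cite{FG1,FG2} study approximate MMS allocations for large $n$.
\end{itemize}

We borrow several ideas. Grouping bundles by rounded profiles appears in \cite{FG2}, and reserving items appears in \cite{EG}. One step of Lemma~\ref{save} adapts the Greedy+Max algorithm \cite{YZA}. The division into cases follows the stability method for perfect matchings (see \cite{KM}), and our switching argument is in the spirit of rainbow Dirac theorems \cite{JK}. Lemma~\ref{few} uses an energy increment, as in weak regularity \cite{FK}.

\section{Proofs of our results}

\subsection{Preliminaries}

We may assume that all shares are positive. Divide each valuation by the share and truncate it at $1$, which preserves submodularity. Given a target $\rho$, a set is \emph{acceptable} if its value is at least $\rho$, and an agent is \emph{served} if she gets an acceptable set. Leftover items are allocated arbitrarily.

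In the proof of Theorem~\ref{main}, each agent has a fixed partition into $n$ sets of value $1$, called her \emph{bundles}. Order each bundle, and let the \emph{weight} $w(e)$ be the marginal of $e$ given its predecessors. A bundle has weight $1$, and each of its subsets has value at least its weight. Ordering an arbitrary set in this way shows that deleting each item with probability at most $p$ loses at most $p$ in expected value.

We write $a\ll b$ if $a$ is chosen sufficiently small in terms of $b$. The notation $o(1)$ refers to $n\to\infty$ with all constants fixed, and we omit immaterial roundings. The random set $R(x)$ contains each item $e$ independently with probability $x_e$, and $Y(t)=R(t\mathbf 1_Y)$. We use three standard facts about a monotone submodular $f:2^\M\to[0,1]$.

\begin{itemize}
\item[(F1)] $\sum_e x_e\E f(e\mid R(x))\le1$. Similarly, given $L$ independent draws from each of several distributions over items, the expected marginals of one further draw from each distribution sum to at most $1/L$. Both hold because $\sum_{e\in S}f(e\mid S-e)\le1$.
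\item[(F2)] \cite{CCPV} If a random set $\mathbf B$ has $\Pr[e\in\mathbf B]\le y_e$, and $x_e\ge1-\exp(-ty_e)$ for all $e$, then $\E f(R(x)\mid\emptyset)\ge(1-\ee^{-t})\E f(\mathbf B\mid\emptyset)$.
\item[(F3)] \cite{CVZ} If all items in the support of $x$ have marginal at most $a$, then $f(R(x))$ falls below its mean by $s$ or more with probability at most $\exp(-s^2/2a)$.
\end{itemize}

For an agent with $n$ bundles let $f(S)=\E v(S\cup Y(T/n))$. Averaging $1\le f(S)+\sum_{e\in B}f(e\mid S)$ over her bundles $B$ and using (F1) gives
\begin{equation}\label{avg}
f(S)+\frac1n\sum_{e\notin Y}f(e\mid S)\ge1-\frac1T\qquad\text{for every }S.
\end{equation}
Removing $\beta n$ items from $Y$ lowers $f$ by at most $\beta T$.

The next lemma is closely related to the feasibility of thinned quantile shares \cite{JMR}. We use it only as a tool, and include a proof.

\begin{lemma}\label{hit}
Let $\mathcal F_1,\dots,\mathcal F_k$ be upward closed families of subsets of $Y$. Put $u_i(t)=\Pr[Y(t)\notin\mathcal F_i]$ and $\tau_i=\int_0^1u_i$. If $\sum_i\tau_i<1$, there are pairwise disjoint sets $S_i\in\mathcal F_i$.
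\end{lemma}
\begin{proof}
We use induction on $|Y|$. Discard the families that contain $\emptyset$, and suppose that $\mathcal F_1$ remains. The remaining families have $u_i(0)=1$ and $u_i(1)=0$. Let $I_{i,e}(t)$ be the probability that $e$ is pivotal for $\mathcal F_i$, so that $\sum_eI_{i,e}=-u_i'$. Committing $e$ to $S_1$ and removing it from $Y$ changes $\sum_i\tau_i$ by $\sum_i\int tI_{i,e}-\int I_{1,e}$. Summed over $e$, this equals $\sum_i\tau_i-1<0$. Commit an item for which the change is negative, and continue.
\end{proof}

\begin{lemma}[Completion]\label{complete}
Fix constants $T,\lambda,\kappa>0$. Let $P$ contain each item of $Y$ independently with probability at least $\lambda$. Fix polynomially many pairs $(i,C)$ with $\E v_i(C\cup Y(T/n))\ge\rho+\kappa$. With probability $1-o(1)$, for every collection of at most $\lambda\kappa n/3T$ of these pairs, the sets $C$ can be made acceptable by adding disjoint subsets of $P$.

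A set $C$ may itself be random, provided that the assumption on $P$ holds outside $C$, conditionally on $C$.
\end{lemma}
\begin{proof}
Put $t=T/\lambda n$. As a function of $P$, the quantity $\E[v_i(C\cup P(t))\mid P]$ is submodular, with marginals at most $t$ and mean at least $\rho+\kappa$. By (F3) and a union bound, with probability $1-o(1)$ it is at least $\rho+\kappa/2$ for all pairs. Then $C\cup P(t)$ is acceptable with probability at least $\kappa/2$, so $C\cup P(jt)$ is unacceptable with probability at most $(1-\kappa/2)^j$. Lemma~\ref{hit} applies with $\tau_i\le2t/\kappa$.
\end{proof}

\begin{lemma}[Sampling]\label{sample}
Let $\kappa\ll\lambda\le1$. Suppose that each of $m$ agents has a monotone submodular $f_j:2^\M\to[0,1]$, and at least $m/8$ disjoint sets $U$ with $f_j(U\mid\emptyset)\ge0.2$, whose items satisfy $f_j(e\mid\emptyset)\le3\kappa$. Offer each item independently, with probability $\lambda$, to a uniformly random agent, who keeps it if it is in one of her sets. With probability at least $0.9$, at least half of the agents get a set $S$ with $f_j(S\mid\emptyset)\ge3\kappa$.
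\end{lemma}
\begin{proof}
By (F2), each agent's expected gain is at least $0.2(1-\ee^{-\lambda/8})\ge\lambda/50$. By (F3), she fails with probability at most $0.05$. Apply Markov's inequality.
\end{proof}

\subsection{Allocations with room to spare}

We first prove Theorem~\ref{relaxed}, since the same tools are needed for Theorem~\ref{main}. Fix a constant $\rho'$ slightly larger than $\rho$.

\begin{definition}
A \emph{plan} for an agent is a random pair $(C,x)$, where the \emph{core} $C$ has at most $k$ items and $x\in[0,T/n]^\M$. Conditionally on $x$, each item must be in $C$ with probability at most $T/n$, and each pair of items with probability at most $(T/n)^2$. Here $k$ and $T$ are constants independent of $n$. The \emph{load} on item $e$ is $\Pr[e\in C]+\E x_e$. The \emph{failure probability} is $\Pr[v(C\cup R(x))<\rho']$.
\end{definition}

A mixture of plans is a plan. The next lemma lets us \emph{boost} a pair $(C,x)$. It makes the failure probability arbitrarily small, while multiplying the load due to $x$ by at most $3/\kappa$.

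\begin{lemma}\label{boost}
Suppose that $\E v(C\cup R(x))\ge\rho'+\kappa$. For every $\eps>0$ there is a random set $D$, of size bounded in terms of $\eps$ and $\kappa$, such that $\Pr[Q\subseteq D]\le\frac2\kappa\prod_{e\in Q}x_e$ for every $Q$, and $\Pr[v(C\cup D\cup R(x))<\rho']\le\eps$ for an independent $R(x)$.
\end{lemma}
\begin{proof}
Let $a\ll\eps,\kappa$, and start with $D=\emptyset$. While some unexposed item has $v(e\mid C\cup D)>a$, expose whether it is in $R(x)$, and if so add it to $D$. Then $|D|\le1/a$. With probability at least $\kappa/2$, the final conditional expectation of $v(C\cup R(x))$ is at least $\rho'+\kappa/2$. Condition $D$ on this event, and apply (F3) to the unexposed items.
\end{proof}

\begin{lemma}\label{base}
Let $\mathbf B$ be a random set that always has value at least $V$, where $(1-\frac1\ee)V>\rho'$. Suppose that $y_e=\Pr[e\in\mathbf B]\le2/n$. For every $\eps>0$ there is a plan with failure probability at most $\eps$ and load at most $(1+\eps)y$. If $|\mathbf B\cap A|\le1$ always, we may also require that the plan \emph{uses at most one item of $A$}, meaning that $|C\cap A|\le1$ and $x$ vanishes on $A$.
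\end{lemma}
\begin{proof}
Ignore items with $y_e=0$. By the separating hyperplane theorem, and rescaling $\eps$, it suffices to do the following. For each price vector $p\ge0$ with $p\cdot y=1$, find a plan whose load costs $1+O(\eps)$, with $k$ and $T$ independent of $p$.

Call an item \emph{expensive} if it is in $A$ or its price exceeds $a$, where $a>0$ is a small constant. List the expensive items of $\mathbf B$, with the item of $A$ first. The \emph{type} of $\mathbf B$ records three things: whether it meets $A$; the listed prices, rounded up to positive multiples of $\eps a$; and the total price of its other items, rounded up to a multiple of $\eps$. With probability at least $\eps/(1+\eps)$ we have $p(\mathbf B)\le1+\eps$, and such sets have boundedly many types. So some type of rounded price $1+O(\eps)$ has probability bounded below by a constant. Condition on that type.

The distribution of the $j$th listed item is called \emph{slot} $j$. Let $C$ consist of one independent draw from each slot, and let $x_e=\Pr[e\in\mathbf B]$ for inexpensive items. With a Poisson$(1)$ number of draws from each slot, (F2) would give expected value at least $(1-\frac1\ee)V$. The expected value is concave in the number of draws from a slot, so exactly one draw does at least as well.

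Let $2\kappa=(1-\frac1\ee)V-\rho'$. With probability at least $\kappa$, we have $\E[v(C\cup R(x))\mid C]\ge\rho'+\kappa$. Condition $C$ on this event, which does not affect its rounded price, and boost. The added set has bounded size and consists of inexpensive items, so it costs at most $\eps$ if $a$ is small enough. We conditioned only on events of constant probability, so the result is a plan.
\end{proof}

We use the following theorem of Kahn \cite{Kahn}. For every $k$ and $\eps>0$ there is $\alpha>0$ with this property. Suppose that a hypergraph with edges of size at most $k$ has a fractional matching of total weight $W$, in which the edges through any two vertices weigh at most $\alpha$. Then it has a matching of size at least $(1-\eps)W$.

\begin{lemma}[Rounding]\label{round}
Suppose that at most $n$ agents have plans with failure probability at most $\eps$, and that the total load on each item $e$ is at most $1-r_e-\sigma$, where $r_e\ge0$ and $\sigma>0$ is a constant. Then there is a random allocation, disjoint from a pool $P$ distributed as $R(r)$, that leaves at most $\eps n+o(n)$ of these agents unserved in expectation. A served agent gets only a core $C$ and items in the support of $x$, for some outcome $(C,x)$ of her plan.
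\end{lemma}
\begin{proof}
Put $\ell_e=\sum_i\E x_{i,e}$ and $y_e=\sum_i\Pr[e\in C_i]$. Let $s_e=1-r_e-\ell_e-\sigma/2\ge y_e+\sigma/2$. Draw the vectors $x_i$ independently, and let $\mu_i$ be the conditional distribution of $C_i$.

Independently, put each item in $P$ with probability $r_e$, in a set $K$ with probability $s_e$, and in a set $Z_i$ with probability $x_{i,e}$. The exception is that if $\sum_ix_{i,e}>\ell_e+\sigma/2$, then $e$ goes to no $Z_i$. By Chebyshev's inequality, this exception has probability $o(1)$, even given one $x_i$.

Form a hypergraph on agents and items. For $C\subseteq K$, give the edge $\{i\}\cup C$ weight $\mu_i(C)/\prod_{e\in C}s_e$. The edges through any two vertices weigh $O(1/n)$. The edges of agent $i$ have expected weight $1$. Sampling one of them by expected weight amounts to drawing $(C,x_i)$ from her plan and conditioning on $C\subseteq K$. Such an edge has two properties.

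First, $C\cup Z_i$ is acceptable with probability at least $1-\eps-o(1)$. Indeed, it is distributed as $C\cup R(x_i)$ with each item deleted with probability $o(1)$, and $\rho'>\rho$.

Second, with probability $1-o(1)$, each of its vertices has total weight at most $1+o(1)$. To see this, consider $e\in C$. The edges through $e$ that contain another vertex of our edge weigh $O(1/n)$. The other edges through $e$ have expected weight at most $y_e/s_e\le1$. The weights of two of them are independent unless they share a second vertex, and such pairs contribute $O(1/n)$ to the variance. So Chebyshev's inequality applies. The argument for the vertex $i$ is the same.

Delete the edges that violate either property, and divide the weights by $1+o(1)$. This gives a fractional matching, to which we apply Kahn's theorem. A matched agent gets $C\cup Z_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{relaxed}]
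Take $\rho=1-\frac1\ee-\eps<\rho'<1-\frac1\ee$. Apply Lemma~\ref{base} to the random sets that define the APS, with a parameter $\eps'\ll\eps$. The total load is at most $1-\eps/2$. Lemma~\ref{round}, with $r_e=\sigma=\eps/4$, leaves at most $3\eps'n$ agents unserved with probability at least $\frac12$. By (F2), $\E v_i(\M(3/n))\ge0.95$, so Lemma~\ref{complete} serves these agents from the pool.
\end{proof}

\subsection{Saving on items that are not heavy}

From now on $\rho=\frac12+c$ and $\rho'=\frac12+2c$. We choose constants from right to left so that
\[
1/n\ll\eps\ll\beta,c\ll\kappa\ll\theta\ll\eta\ll\gamma\ll\delta\ll1 .
\]
For a given agent, an item is \emph{heavy} if its weight is at least $\frac12-\delta$, \emph{light} if its weight is at most $0.2$, and \emph{medium} otherwise. A bundle has at most two heavy items and at most four items that are not light. If it has two heavy items, it has no medium one.

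\begin{lemma}\label{save}
There is $\sigma>0$, depending only on $\delta$, with the following property. Let $\mathcal B$ consist of $n'\ge n/2$ bundles of an agent. She has a plan, supported on these bundles, with failure probability at most $\eps$. Its load is at most $(1+\eps)/n'$ on heavy items and at most $(1-\sigma)/n'$ on the others.

If each bundle of $\mathcal B$ has exactly one item of a set $A$, and that item is heavy, then the plan can be chosen to use at most one item of $A$.
\end{lemma}
\begin{proof}
We mix two plans. For the first, pack the light items of each bundle into ten groups of weight at most $0.2$, some possibly empty. (Merging groups while possible leaves at most nine.) Let $\mathbf B$ be a random bundle of $\mathcal B$ with a random group removed. Since $0.8(1-\frac1\ee)>0.505$, Lemma~\ref{base} applies. It gives load $0.9(1+\eps)/n'$ on light items and $(1+\eps)/n'$ on the others.

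Put $L=2\delta^{-3}$, $L'=12L\delta^{-3}$, $\zeta=\delta^2/6L$ and $\sigma'=\delta^2\zeta^3/8$. Let $n'y_e$ equal $1$, $1-\sigma'$ and $L'$ on heavy, medium and light items, respectively. The second plan will have load at most $(1+O(\eps))y$. Using it with probability $0.05/L'$, and rescaling $\eps$, proves the lemma.

As in Lemma~\ref{base}, fix prices with $p\cdot y=1$, and condition on a type of constant probability. The slots are now the items that are not light, with the item of $A$ first. The type records which slots are heavy, their rounded prices $q_j>0$, and the rounded total price of the light items. We choose it so that
\[
\sum_{j\text{ heavy}}q_j+(1-\sigma')\sum_{j\text{ medium}}q_j+L'\cdot(\text{light price})\le1+O(\eps).
\]
On light items, let $x_e$ be $L$ times the conditional probability that $e$ is in the bundle.

It suffices to find a bounded multiset of slots with three properties. It uses each heavy slot at most once. Its price is at most the first two terms above. Finally, independent draws from it, together with $R(x)$, have expected value at least $\frac12+\delta^3$. We can then condition the core as in Lemma~\ref{base} and boost with margin $\delta^3/4$, at a cost of at most $L'$ times the light price.

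If there is no medium slot, use each slot once. The expected value is at least $1-\frac1\ee$, as before.

Otherwise, sort the medium slots by decreasing price, and cut the list at the first place, if any, where the price drops by a factor larger than $1/\zeta$. Slots after the cut are \emph{cheap}, and all other slots are \emph{main}. Let $q$ be the least price of a main medium slot. The medium prices sum to at most $4q/\zeta^3$. Draw $L$ times from each cheap slot, at a cost of at most $\delta^2q/2$.

For a multiset $S$ of main slots, let $P(S)$ be the expected value of the cheap draws, $R(x)$, and draws from $S$. It now suffices to find $S$ with $P(S)\ge\frac12+\delta^3$ whose price is at least $\delta^2q$ below the total price of the main slots. Add a fresh random bundle of the type to these draws. By (F1), its light and cheap items have total expected marginal at most $2/L=\delta^3$. Hence for every main slot $o$ and every $S$,
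\begin{equation}\label{key}
P(S+o)+\sum_{j\ne o}P(j\mid S)\ge1-\delta^3 ,
\end{equation}
where the sum is over main slots.

If there are at most two main slots, omit a medium one. The rest of the bundle weighs more than $\frac12+\delta$, so the same use of (F1) gives expected value at least $\frac12+\delta-\delta^3$.

So suppose that there are three or four main slots. Let $o$ be the heavy slot if there is one, and the most expensive slot otherwise.

\emph{Case $P(o)\ge\frac12-\delta$.} This includes the case that $o$ is heavy. Let $S$ contain four copies of every other main slot. By (F1) and \eqref{key}, $P(S+o)\ge0.74$. As $|S|\le12$, some $j\ne o$ has $P(o+j)\ge P(o)+(0.74-P(o))/12\ge0.51$. The pair $\{o,j\}$ omits a main medium slot, and saves at least $q$.

\emph{Case $P(o)<\frac12-\delta$.} Let $Q\ge2q$ be the total price of the other main slots. Start from $S=\emptyset$. While $P(S+o)<\frac12+\delta^3$, add the slot $j\ne o$ that maximizes $P(j\mid S)/q_j$. By \eqref{key}, this ratio is at least $(\frac12-2\delta^3)/Q$, so the number of steps is bounded. As long as $P(S)-P(\emptyset)<\delta/2$, we have $P(S+o)<\frac12-\delta/2$, and the ratio is at least $(\frac12+\frac\delta2-\delta^3)/Q$. So every greedy prefix of value below $\frac12+\delta^3$ costs at most
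\[
Q\left(\frac{\delta/2}{\frac12+\frac\delta2-\delta^3}+\frac{\frac12+\delta^3-\frac\delta2}{\frac12-2\delta^3}\right)=Q(1-\delta^2+O(\delta^3)).
\]
Adding either $o$ or the next greedy slot to the last such prefix reaches $\frac12+\delta^3$, at an additional cost of at most $q_o$. We save at least $\delta^2Q/2\ge\delta^2q$.
\end{proof}

The next two subsections prove the following proposition.

\begin{proposition}\label{nolarge}
There is $n_1$ such that if $n\ge n_1$ and $v_i(e)<\rho$ for all $i$ and $e$, then all agents can be served.
\end{proposition}

Let $X$ be the set of items that are heavy for at least $(1-\eta)n$ agents. Then $|X|\le2n/(1-\eta)$. We distinguish cases by the size of $X$.

\subsection{The case $|X|\le(2-\eta)n$}

Let $Y_i$ consist of all items except those items of $X$ that are heavy for $i$. Put $T=10/\eta$ and $Z_i=Y_i(T/n)$. At least $\eta n/2$ bundles of $i$ have at most one item outside $Y_i$, and the rest of such a bundle has value at least $1-\rho$. By (F2), $\E v_i(Z_i)\ge0.49$.

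In each bundle, agent $i$ \emph{designates} one item $e\notin Y_i$ with $\E v_i(Z_i+e)\ge0.6$, if there is one. If there is none, the part $U$ of the bundle inside $Y_i$ satisfies $\E v_i(Z_i\cup U)\ge1-2(0.6-0.49)=0.78$. Let $\varphi$ be the fraction of her bundles with no designated item.

Her \emph{auxiliary plan} picks a random bundle and starts from $x=\frac Tn\mathbf 1_{Y_i}$. If the bundle has a designated item, that item is the core. Otherwise the core is empty, and $x$ is increased by $1/\varphi n$ on all the parts $U$; by (F2), the expected value then exceeds $0.6$. In both cases we boost with margin $0.05$. A branch of probability below $\eps$ is replaced by the empty plan.

The failure probability is $O(\eps)$. The load is at most $1/n$ on designated items, zero on other items outside $Y_i$, and at most $T'/n$ on $Y_i$, where $T'$ depends only on $\eta$.

Each agent uses her auxiliary plan with probability $\theta$, and the plan of Lemma~\ref{save} otherwise. Let $\xi_e$ be the fraction of agents who designate $e$. We claim that
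\begin{equation}\label{load}
\text{the total load on $e$ is at most }1+\eps-\theta(1-\xi_e).
\end{equation}
For $e\in X$, an agent who does not designate $e$ has load at most $(1+\eps-\theta)/n$, since $\theta T'\ll\sigma$. An item $e\notin X$ is not heavy for more than $\eta n$ agents, so its total load is at most $1+\eps-\eta\sigma+\theta T'\le1-\theta$.

Let $A=\{e:\xi_e\ge1-\beta^2\}$. Each agent designates at most $n$ items, so $|A|\le n/(1-\beta^2)$.

\paragraph{Subcase 1: $|A|\le(1-\beta^2)n$.}
Every agent has at least $\beta^2n$ bundles that avoid $A$. By (F2), boosting the pair $(\emptyset,\frac3{\beta^2n}\mathbf 1_{\M\setminus A})$ gives a plan with load $O(1/\beta^2n)$ outside $A$ and zero on $A$. Mix it in with a probability $\theta'$ such that $\eps\ll\theta'\ll\theta\beta^4$. By \eqref{load}, all total loads become at most $1-\theta'/2$. Lemmas~\ref{round} and~\ref{complete} now serve everyone, as in the proof of Theorem~\ref{relaxed}.

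\paragraph{Subcase 2: $|A|>(1-\beta^2)n$.}
Call an agent \emph{typical} if she designates all but at most $\beta n$ items of $A$. At most $2\beta n$ agents are not typical. A typical agent has at least $(1-3\beta)n$ bundles that contain exactly one item of $A$, that item being designated.

Put $T^*=T/\kappa$ and $f_i(S)=\E v_i(S\cup(\M\setminus A)(T^*/n))$. For a typical agent, (F2) applied to these bundles without their items of $A$ gives $f_i(\emptyset)\ge\frac12-\kappa$. Call $S$ \emph{promising} for $i$ if $f_i(S)\ge\frac12+\kappa$. We will serve most agents directly, and give each of the others a promising set.

\emph{Step 1: agents who are not typical.} By \eqref{avg}, the average of $f_i(a)$ over $a\in A$ is at least $0.9$. So at least half of the items of $A$ are promising for $i$. Give these agents distinct promising items of $A$.

\emph{Step 2: agents who avoid $A$.} Put $d=\max(n-|A|,0)\le\beta^2n$. We must provide for $d$ \emph{special} agents without using $A$. As long as fewer than $d$ have been chosen, look for a further typical agent with a promising set of at most one unused item outside $A$. Give it to her and make her special. Let $F$ be the set of items given in this way, and let $d'$ be the number of special agents still missing.

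If $d'>0$, choose $2d'$ other typical agents as \emph{candidates}. Each has $d'$ bundles that avoid $A\cup F$. These bundles have $f_i(B\mid\emptyset)\ge0.2$, and their items have $f_i(e\mid\emptyset)\le2\kappa$. We return to the candidates in Step~3.

\emph{Step 3: the bulk.} Hold back $20\beta n$ more typical agents, and call the remaining typical agents the \emph{bulk}. Rebuild the mixed plan of each bulk agent with two changes. Use only bundles that have exactly one item of $A$, which is designated, and no item given in Steps 1 and 2. There are at least $(1-6\beta)n$ such bundles. Also remove $A\cup F$ from $Y_i$. This removes at most $2\beta n$ items, so it changes the value $0.6$ to at least $0.59$.

Each plan now uses at most one item of $A$, and no item outside $A$ is used as a designated item. The calculation for \eqref{load} bounds the total load outside $A$ by $(1+7\beta)(1+\eps-\theta)\le1-\theta/2$. On $A$ it is at most $(1-20\beta)(1+7\beta)(1+\eps)\le1-\beta$.

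Apply Lemma~\ref{round}, with $r_e=\theta/4$ outside $A\cup F$ and $r_e=0$ elsewhere. With probability at least $0.9$, at most $\beta n$ bulk agents are unserved. Split the pool into $P_1$ and $P_2$ by fair coins. Use $P_1$ to apply Lemma~\ref{sample} to the candidates, with $\lambda=\theta/8$. With probability at least $0.9$, it gives promising sets to $d'$ of them, and these become special.

\emph{Step 4: an exact matching.} Let $n'$ be the number of agents who are neither served nor holding a promising set. They are all typical, and $20\beta n\le n'=O(\beta n)$. The $d$ special agents took no item of $A$, and every other agent took at most one. So at least $n'$ items of $A$ are unused. Fix $n'$ of them.

Each of the $n'$ agents designates all but $\beta n$ of these items, and each item is designated by all but $\beta^2n$ agents. So the bipartite designation graph has minimum degree above $n'/2$, and has a perfect matching. A designated item has $f_i(e)\ge0.59$, so it is promising.

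\emph{Step 5: completion.} The $O(\beta n)$ unserved agents now hold disjoint promising sets. Removing $F$ from $\M\setminus A$ lowers $f_i$ by at most $\beta^2T^*\ll\kappa$. Since $\beta\ll\kappa\theta/T^*$, Lemma~\ref{complete} completes all these sets from $P_2$ with probability $1-o(1)$. Its last sentence covers the sampled sets of the candidates. All the required events hold together with positive probability.

\subsection{The case $|X|>(2-\eta)n$}

Two heavy items in the same bundle form a \emph{heavy pair}, whose value is at least $1-2\delta$. We will repeatedly use the inequality
\begin{equation}\label{exch}
v(U+x)+v(U+y)\ge v(U)+v(\{x,y\}).
\end{equation}
We first deal with exceptional agents and with any shortage of items.

\begin{lemma}[Balancing]\label{balance}
Let $\omega\ll\delta$ be a positive constant. Let $A_1,A_2$ be disjoint sets whose sizes are within $\omega n$ of $n$. Suppose that all but $\omega n$ agents are declared \emph{regular}, and that each regular agent has at least $(1-\omega)n$ heavy pairs inside $A_1\cup A_2$. Then we can serve $O(\omega n)$ agents, including all irregular ones, so that each of $A_1,A_2$ has at least as many unused items as there are unserved agents.
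\end{lemma}
\begin{proof}
For a regular agent $j$ and $s\in\{1,2\}$, let $g_j^s(S)$ be the average of $v_j(S+a)$ over $a\in A_{3-s}$. Then $\frac12-2\delta\le g^s_j(\emptyset)<\rho$. Call $S$ an \emph{$s$-substitute} for $j$ if $g_j^s(S)\ge\frac12+\delta$. In that case $S+a$ is acceptable for at least a $\delta$ fraction of $a\in A_{3-s}$. An item that is not an $s$-substitute has marginal at most $3\delta$. A set of marginal at least $3\delta$ is an $s$-substitute.

We maintain disjoint sets $S_1,S_2$, initially $A_1,A_2$. Each item of $S_s\setminus A_s$ will be an $s$-substitute for its \emph{owner}, and owners will be distinct regular agents. A regular agent is \emph{fresh} if she has not yet been used. Only $O(\omega n)$ agents will be used.

\emph{Stage 1: adding items.} While some $S_s$ has size below $n+3\omega n$, and some item outside $S_1\cup S_2$ is an $s$-substitute for a fresh agent, add the item to $S_s$ with that agent as owner. At the end put $W=S_1\cup S_2$ and $D=2n-|W|$. Call the items outside $W$ \emph{free}. Summing over the bundles $B$ of a regular agent $j$, put
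\[
u_j=\sum_B(2-|B\cap W|)^+\le2\omega n,\qquad\text{so that}\qquad u_j-D=\sum_B(|B\cap W|-2)^+\ge0 .
\]

\emph{Stage 2: sampled substitutes.} Let $d_s$ be $n-|S_s|$, minus the number of $s$-substitutes produced in this stage. We arrange that at least half of the currently fresh agents satisfy
\begin{equation}\label{credit}
u_j-D\le-2(d_1+d_2).
\end{equation}
If some $S_s$ reached size $n+3\omega n$, then $d_1+d_2=D\le-2\omega n$, and \eqref{credit} already holds.

Otherwise, no free item is a substitute for a fresh agent. Let $u\ge D$ be a median of $u_j$ over fresh agents. It suffices to produce $u$ substitutes, so assume that $u>0$. An agent with $u_j\ge u$ has at least $u/2$ bundles with at most one item of $W$. The free part $U$ of such a bundle has value at least $1-\rho$. Averaging \eqref{exch} over her heavy pairs gives $g_j^1(U)+g_j^2(U)\ge1.48$.

So for some $s$, at least a quarter of the fresh agents each have at least $u/4$ disjoint free sets with $g_j^s(U)\ge0.74$. Apply Lemma~\ref{sample} to $2u$ of these agents, with $\lambda=0.01$ and with $\delta$ in place of $\kappa$. With probability at least $0.9$ it produces $u$ substitutes with distinct owners.

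\emph{Stage 3: transfers.} By \eqref{credit}, $d_1+d_2\le0$. If neither $d_s$ is positive, skip this stage. Otherwise, say $d_1>0$. While $d_1>0$ and some item of $S_2$ is a $1$-substitute for a fresh agent, move the item to $S_1$ and make that agent its owner. Any previous owner is released. This preserves $W$ and $d_1+d_2$.

If $d_1$ remains positive, then no item outside $S_1$ is a $1$-substitute for a fresh agent. Take $2d_1$ fresh agents who satisfy \eqref{credit}. Each has $d_1$ bundles that avoid $S_1$. Together, these $d_1$ bundles contain at most $2d_1+u_j-D\le2|d_2|$ items of $S_2$.

Apply Lemma~\ref{sample} to these bundles, with $\lambda=0.01$. With probability at least $0.9$ it produces $d_1$ further $1$-substitutes. In expectation it takes at most $0.02|d_2|$ items of $S_2$, so with probability at least $0.98$ it takes at most $|d_2|$. Remove these items from $S_2$, releasing their owners.

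\emph{Stage 4: serving.} Each side $s$ now has at least $n$ \emph{units}, where a unit is an item of $S_s$ or a sampled $s$-substitute. Each owner of an $s$-substitute takes it, together with an unused item of $A_{3-s}\cap S_{3-s}$ that makes it acceptable. This can be done greedily because $\omega\ll\delta$.

Now consider an irregular agent. Let $f(S)=\E v(S\cup Y(100/n))$, where $Y$ is the set of free items. For independent uniform $a_1\in A_1$ and $a_2\in A_2$, inequality \eqref{avg} gives
\[
f(S)+\E f(a_1\mid S)+\E f(a_2\mid S)\ge0.98\qquad\text{for every }S.
\]
Put $m_s=\E f(a_s)$ and $\Phi=\E f(\{a_1,a_2\})$. Taking $S=\emptyset$ gives $m_1+m_2\ge0.98$. Taking $S$ to be an independent copy of $\{a_1,a_2\}$ gives $\Phi+(\Phi-m_2)+(\Phi-m_1)\ge0.98$. Thus $\Phi\ge0.65$, and at least $\frac18$ of the pairs have $f$-value at least $0.6$. Give each irregular agent such a pair of unused items, from $A_1\cap S_1$ and $A_2\cap S_2$. Complete these pairs by Lemma~\ref{complete}, using a pool of free items of density $0.01$.

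The two samplings and the completion use disjoint events of probability $0.01$ for each item. Our choices of agents and transfers in Stages 1--3 do not depend on the outcomes. So everything succeeds with positive probability. Every served agent has consumed exactly one unit of each side, and all remaining units of side $s$ are items of $A_s$.
\end{proof}

We now prove Proposition~\ref{nolarge} in the present case. All but $3\sqrt\eta n$ agents find all but $\sqrt\eta n$ items of $X$ heavy. Call them \emph{typical}. Each has at least $(1-2\sqrt\eta)n$ heavy pairs inside $X$.

A triple $(i,a,b)$ is \emph{good} if $\{a,b\}$ is acceptable for $i$. A \emph{split} is a pair of disjoint sets $A_1,A_2\subseteq X$, with sizes within $\gamma n$ of $n$, such that all but a $\gamma$ fraction of the triples with $a\in A_1$ and $b\in A_2$ are good.

\paragraph{Subcase 1: there is a split.}
Consider the agents and items for which more than a $\sqrt\gamma$ fraction of the triples containing them are bad. There are $O(\sqrt\gamma n)$ of them. Remove these items from $A_1$ and $A_2$. Declare these agents irregular, along with the agents who are not typical. Apply Lemma~\ref{balance} with $\omega=O(\sqrt\gamma)$, and keep $n'$ items on each side for the $n'$ unserved agents. For every remaining agent and item, only an $O(\sqrt\gamma)$ fraction of the triples containing it are bad.

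Take a maximum matching of good triples. It has size at least $n'/2$, since otherwise an uncovered agent has a good triple with uncovered items. Suppose that $i,a,b$ are uncovered. Pick two matched triples $(j,a_j,b_j)$ and $(l,a_l,b_l)$ at random. Each of
\[
(i,a_j,b_l),\qquad(j,a_l,b),\qquad(l,a,b_j)
\]
is bad with probability $O(\sqrt\gamma)$. So for some choice all three are good, which enlarges the matching. Hence the matching is perfect.

\paragraph{Subcase 2: there is no split.}
Halve $X$ arbitrarily, and apply Lemma~\ref{balance} with $\omega=O(\sqrt\eta)$ and the typical agents as the regular ones. This leaves $n'$ typical agents and a set $X'\subseteq X$ of $2n'$ unused items. Below, \emph{almost all} means all but $O(\omega n)$. Each agent has $(1-O(\omega))n$ heavy pairs in $X'$, and each item is heavy for almost all agents.

Call a pair \emph{strong} for an agent if its value is at least $0.74$. By \eqref{exch}, a heavy item forms a strong pair with at least one member of every heavy pair.

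\emph{A nearly perfect matching.} Assign the agents distinct uniformly random \emph{anchors} from $X'$. Join each agent to the non-anchor items that form a strong pair with her anchor. An agent with a heavy anchor has expected degree at least $(\frac12-O(\omega))n$. So does a non-anchor item, since it is heavy for almost all agents. By concentration for random permutations, there is an outcome in which almost all agents, and all non-anchor items, have degree at least $(\frac12-O(\omega))n$.

A vertex cover either contains almost all agents, or contains all non-anchor items, or misses both an agent and an item of such degree. In each case it has size at least $(1-O(\omega))n$. By K\"onig's theorem, we can give disjoint strong pairs to almost all agents.

\emph{Augmenting.} We serve the other agents one at a time, changing at most four pairs each time. Thus almost all agents hold strong pairs throughout. Suppose that agent $i$ is unserved and that no such augmentation exists. Let $z,z'$ be two unused items of $X'$.

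Suppose that an agent holds a strong pair and finds $z$ heavy. By \eqref{exch}, she can replace one of her items by $z$ and keep value at least $0.61$. Let $U$ contain one such replaceable item from each such agent, and define $U'$ in the same way for $z'$. Both sets have size $(1-O(\omega))n$. Agent $i$ accepts no pair $y\in U$, $y'\in U'$ held by different agents, as this would give an augmentation.

If the items of such a pair are heavy for $i$, then $v_i(y\mid y')$ and $v_i(y'\mid y)$ are at most $2\delta$. Passing through a suitable $y'$, we get $v_i(y_1\mid y_2)\le4\delta$ for all $y_1,y_2\in U$ that are heavy for $i$. So $U$ contains at most one item of each of her heavy pairs. Given its size, $U$ contains exactly one item of almost all of them.

If $\{x,y_1\}$ is such a pair with $y_1\in U$, then every heavy $y_2\in U$ satisfies $v_i(\{x,y_2\})\ge1-6\delta$. Hence $i$ accepts all but an $O(\omega)$ fraction of the pairs in $U\times(X'\setminus U)$. More specifically, she accepts the current pair of almost every agent $j$.

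For such a $j$, give her pair to $i$, so that $j$ becomes unserved. Agent $j$ cannot be served using $z$ and $z'$ as above, since that would be an augmentation changing four pairs. So the same argument applies to $j$, with $U$ and $U'$ each changed by at most one item. Thus almost every agent accepts all but an $O(\omega)$ fraction of $U\times(X'\setminus U)$. As $\omega\ll\gamma$, this is a split, a contradiction.

This completes the proof of Proposition~\ref{nolarge}.\qed

\subsection{Large items}

Giving away items that are acceptable on their own may leave fewer than $n_1$ agents. In that case we exploit the freedom to choose which agents remain.

We use fair contention resolution \cite{FV}. Suppose that agents request an item independently, with probabilities summing to at most $1$. Then there is a rule under which each requester gets it with conditional probability at least $1-\frac1\ee$. We may assume that a sole requester always gets it.

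\begin{lemma}\label{few}
For every $k$ there is $N$ with the following property. Among any $N$ or more agents, each having $k$ disjoint bundles of value $1$, some $k$ agents can be given disjoint subsets of their bundles of value at least $0.6$ each.
\end{lemma}
\begin{proof}
Let $w_i$ be the weights of agent $i$, taken to be zero outside her $k$ bundles. Let $\mu$ be the average of the $w_i$, so $\mu(\M)=k$. Ignore items with $\mu(e)=0$.

Fix a sufficiently fast growing sequence $1\le\Lambda_0<\dots<\Lambda_{1000k}$, depending only on $k$. For some consecutive terms $\Lambda,\Lambda'$, at least half of the agents have weight at most $0.002$ on the items with $\Lambda\mu(e)<w_i(e)\le\Lambda'\mu(e)$. Keep only these agents. Call $e$ \emph{common} for $i$ if $w_i(e)\le\Lambda\mu(e)$, and \emph{private} for $i$ if $w_i(e)>\Lambda'\mu(e)$. The private items of an agent have $\mu$-measure at most $k/\Lambda'$.

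Let $r_{ij}$ be the indicator of the common items in bundle $j$ of agent $i$, and let $h_{ij}=r_{ij}w_i/\mu\le\Lambda$. View $\psi_i=(r_{ij},h_{ij})_{j\le k}$ as a vector in $L^2(\mu)^{2k}$. Its norm is bounded in terms of $k$ and $\Lambda$. Let $\eps'\ll1/k\Lambda$. We find a group $G$ containing at least a fraction $a=a(k,\Lambda)>0$ of all agents, such that:
\begin{enumerate}
\item[(a)] for each item with $\mu(e)>\eps'$, the values $r_{ij}(e)$ are the same for all $i\in G$;
\item[(b)] for each unit vector $\phi$, the variance of $\langle\psi_i,\phi\rangle$ over $i\in G$ is at most $\eps'$.
\end{enumerate}
Property (a) follows by the pigeonhole principle, as there are at most $k/\eps'$ such items.

If (b) fails for $\phi$, divide $G$ into boundedly many classes by placing $\langle\psi_i,\phi\rangle$ in short intervals. The squared norm of the class mean of $\psi_i$ exceeds that of the mean over $G$ by at least $\eps'/2$ on average. Norms are bounded, so some class containing a constant fraction of $G$ has an increase of at least $\eps'/4$. Pass to that class. This can happen only boundedly often.

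Draw agents $i_1,\dots,i_k$ independently from $G$. They are distinct with probability close to $1$ if $N$ is large. Agent $i_j$ takes the private items of her $j$th bundle and requests its common items. For each item, the requests are independent and their probabilities sum to at most $1$. Resolve contention independently for different items. Finally, each agent gives up all items that are private for another chosen agent. The resulting sets are disjoint.

Let $m_j$ be the mean over $G$ of the common weight in bundle $j$. Let $W_j$ be the expected weight that $i_j$ wins in contention resolution, given the chosen agents. Then $\E W_j\ge(1-\frac1\ee)m_j$. Each of the following three bounds fails with probability far below $1/k$.
\begin{itemize}
\item $W_j\ge\E W_j-0.001$, and the common weight in the $j$th bundle of $i_j$ is at most $m_j+0.001$. Indeed, both quantities are affine in each $\psi_{i_l}$ when the others are fixed, with a coefficient vector of norm at most $\Lambda\sqrt k$. By (b) and the Efron--Stein inequality, their variances are at most $k^2\Lambda^2\eps'$.
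\item The weight actually won is at least $W_j-0.001$. By (a), only items of weight at most $\Lambda\eps'$ are contested, so the conditional variance is at most $\Lambda\eps'$.
\item The weight given up is at most $0.001$. The average of $w_i$ over $G$ is at most $\mu/a$, so the expected weight given up is at most $k^2/a\Lambda'$. This is negligible by the growth of the sequence.
\end{itemize}
So with positive probability, every $i_j$ gets weight at least $0.994-m_j/\ee>0.6$.
\end{proof}

We can now prove that $(\frac12+c)$-MMS allocations exist for all $n\ge n_0$.

\begin{proof}[Proof of Theorem~\ref{main}]
While some unserved agent finds a single unused item acceptable, give it to her. Let $H$ be the set of items given, and let $k=n-|H|$ be the number of unserved agents. Every agent has at least $k$ bundles that avoid $H$. If $k=0$, we are done. If $k\ge n_1$, each unserved agent extends $k$ such bundles to a partition of $\M\setminus H$, and Proposition~\ref{nolarge} applies.

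So let $1\le k<n_1$. For an unserved agent $i$, put $f_i(S)=\E v_i(S\cup(\M\setminus H)(8k/n))$. By \eqref{avg}, the average of $f_i(a)$ over $a\in H$ is at least $1-\frac1{8k}$. Hence $f_i(a)<0.75$ for at most a $\frac1{2k}$ fraction of $H$. So at least half of the items of $H$ have $f_i(a)\ge0.75$ for all $k$ unserved agents.

For $n_0$ large, Lemma~\ref{few} applies to the holders of these items. It gives $k$ of them disjoint subsets of $\M\setminus H$ of value at least $0.6$. They hand their items of $H$ to the $k$ unserved agents, one each.

Finally, draw $P=(\M\setminus H)(0.001/k)$ and remove it from the $k$ new sets. By Markov's inequality, with probability at least $0.98$ all of them keep value at least $0.55$. By Lemma~\ref{complete}, with probability $1-o(1)$ the $k$ handed items can be completed to acceptable sets from $P$. When both events occur, every agent is served.
\end{proof}

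\end{document}
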